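\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\capa}{cap}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Euclidean geometry of the three-dimensional\\ random interlacement at low intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-scale metric of the random interlacement on $\Z^3$ as the intensity $u$ tends to zero. The time constant of the chemical distance satisfies $\rho_u(x)\sim\kappa\,u\,m_{\lfloor u^{-2}\rfloor}|x|$. Here $|x|$ is the Euclidean norm, $\kappa$ is a positive constant, and $m_N$ is the expected distance between the endpoints of an $N$-step walk inside its trace, which is regularly varying. In particular, the normalized limit shape converges to the Euclidean ball. This answers a question of \v{C}ern\'y and Popov in dimension three.
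\end{abstract}

\section{Introduction}

Sznitman's random interlacement $\cI^u$ \cite{Sz1} is the union of a Poisson cloud of doubly infinite random walks on $\Z^d$, $d\ge3$, with intensity $u>0$. Procaccia and Tykesson \cite{PT}, and independently R\'ath and Sapozhnikov \cite{RS}, showed that $\lceil d/2\rceil$ trajectories suffice to join any two of its points. Counting trajectories says little about the length of a connection. \v{C}ern\'y and Popov \cite{CP} proved that the graph distance on $\cI^u$ is asymptotic to a deterministic norm $\rho_u$. They asked whether the unit ball of $\rho_u$ becomes round as $u\to0$, and how its size behaves.

For $d\ge5$, Hern\'andez-Torres, Procaccia and Rosenthal \cite{HPR} showed that $\rho_u=u^{-1/2+o(1)}$, and Hern\'andez-Torres, Li, Procaccia and Shiraishi \cite{HLPS} recently proved roundness. The three-dimensional case is posed in \cite[Open problem 3]{HLPS}. We solve it, and also find the size of the ball (Theorem~\ref{thm:main} is the exact statement):

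\medskip
{\it As $u\to0$, the limit shape of the random interlacement on $\Z^3$ is asymptotic to a Euclidean ball. Up to a constant factor and a relative error $o(1)$, travelling a distance $1/u$ costs as much as crossing the trace of a single walk of $u^{-2}$ steps.}
\medskip

In high dimensions a shortest path follows each trajectory at a positive speed, so that length is essentially time. In three dimensions there are shortcuts on every scale, and length grows with an unknown exponent. It is accumulated at the lattice scale, so the rotational symmetry of Brownian motion does not by itself remove the orientation of the lattice.

We compare two lattices along short pieces of Brownian path which locally separate the trace, called beads. The central step shows that \emph{every} path in the trace crosses beads of any prescribed type of positive probability. We deduce this from the criticality of the sign clusters of the Gaussian free field, using Lupu's isomorphism \cite{Lu}, an estimate of Cai and Ding \cite{CD}, and an interpolation in the manner of Aizenman and Grimmett \cite{AG}. An argument with optimal Lipschitz constants, modelled on the one of Gwynne and Miller \cite{GM} for Liouville quantum gravity, then shows that all subsequential limits of the lattice distance agree.

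The closest work in dimension three is by Shiraishi \cite{Sh}. He obtained a growth exponent and subsequential limiting pseudometrics for the intersection graph of Brownian time intervals. The quantity $\bar\ell$ below, its tail bound and the use of record scales are taken from his paper.

Section~\ref{s:prelim} contains the definitions and the main theorem. Section~\ref{s:beads} shows that beads cannot be avoided, and Section~\ref{s:comp} identifies the limiting distance. The two halves of the theorem are proved in Sections~\ref{s:upper} and~\ref{s:lower}. Three routine estimates are left to the Appendix.

The letters $c,C$ stand for positive constants that may vary between occurrences. They may depend on parameters already fixed, but never on the scale or the intensity.

\section{Preliminaries}\label{s:prelim}

\subsection{Random interlacements}

We write $B(x,r)$ for the open Euclidean ball in $\R^3$, or for its lattice points, and $B(r)=B(0,r)$. Let $S$ be simple random walk on $\Z^3$, with law $P_x$ and Green function $g$. Let $e_K$ and $\capa(K)$ be the equilibrium measure and capacity of a finite set $K$. In the interlacement at level $u$, the trajectories that meet $K$, followed from their first entrance, form a Poisson process of intensity $u\sum_xe_K(x)P_x$.

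A family of walks defines a graph in two ways. One may keep only the traversed edges, as in \cite{HPR,HLPS}, or join all neighbouring visited vertices, as in \cite{CP}. Everything below holds for either convention. Let $d_u$ be the graph distance on $\cI^u$, and let $[x]$ be the point of $\cI^u$ nearest to $x$, with a translation invariant rule for ties. By \cite{CP,HPR} there is a norm $\rho_u$ on $\R^3$ such that, for $x\in\Z^3$,
\begin{equation}\label{e:rho}
\rho_u(x)=\lim_{k\to\infty}\frac{d_u([0],[kx])}{k}\quad\text{a.s.},\qquad \rho_u(x)\le\E\, d_u([0],[x]).
\end{equation}
Let $\ell(i,j)$ be the distance from $S_i$ to $S_j$ in the graph defined by $S[i,j]$, and put $m_N=\E\,\ell(0,N)$. Times are rounded down when necessary.

\begin{thm}\label{thm:main}
There is $\kappa\in(0,\infty)$ such that, uniformly over unit vectors $x\in\R^3$,
\[
\lim_{u\to0}\frac{\rho_u(x)}{u\,m_{\lfloor u^{-2}\rfloor}}=\kappa .
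\]
Moreover, there is $\theta\in[1/2,1]$ such that $m_{tN}/m_N\to t^\theta$ for every $t>0$. Thus $\rho_u(x)$ is regularly varying at $u=0$ with index $1-2\theta$. The numbers $\kappa$ and $\theta$ are the same for both conventions.
\end{thm}

Two standard estimates will be used. For every $p\ge1$,
\begin{equation}\label{e:cap}
P_0\big[\capa(S[0,N])\le\sqrt N/t\big]\le C(p)\,t^{-p}.
\end{equation}
Indeed, the capacity is at least $N^2/\sum_{i,j\le N}g(S_i,S_j)$, and the sum has $L^p$ norm $O(N^{3/2})$. Also, if $A\cup\{x\}\subset B(R)$ with $R$ large, then
\begin{equation}\label{e:hit}
P_x\big[S\text{ hits $A$ within $R^2$ steps, before leaving }B(2R)\big]\ge c\capa(A)/R .
\end{equation}
To see this, note that the sum of $e_A(S_i)$ over these steps has mean at least $c\capa(A)/R$, and conditional mean at most $1$ given a hit.

\subsection{Marked Brownian motion}

Put $\bar\ell(i,j)=\max_{i\le a\le b\le j}\ell(a,b)$ and $M_N=\E\,\bar\ell(0,N)$. Both $\ell$ and $\bar\ell$ are subadditive over adjacent intervals. As in \cite{Sh}, cut time whenever the value of $\bar\ell$ since the previous cut exceeds $2M_N$. Each further cut occurs before time $N$ with conditional probability at most $1/2$. Hence
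\begin{equation}\label{e:tail}
\pr[\bar\ell(0,N)>tM_N]\le Ce^{-ct}.
\end{equation}

For the moment, let $N\to\infty$ along a sequence for which
\begin{equation}\label{e:reg}
M_L\le C(L/N)^{1/4}M_N\qquad(1\le L\le N).
\end{equation}
Lemma~\ref{l:reg} will remove this restriction. Define
\[
W^N_t=S_{Nt}/\sqrt N,\qquad Y^N(s,t)=\ell(Ns,Nt)/M_N,\qquad Z^N(s,t)=\bar\ell(Ns,Nt)/M_N .
\]
By \eqref{e:tail} and \eqref{e:reg}, $Z^N$ is tight for locally uniform convergence, and its limits are continuous and vanish on the diagonal.

If $[s,t]$ is extended to $[s,t+a]$, then $Y^N$ increases by at most $Z^N(t,t+a)$. It decreases by at most $Z^N(t-\sqrt a,t)$, unless the new piece meets or neighbours the part of the walk before time $t-\sqrt a$. The exception has probability $O(a^c)+o(1)$. The left endpoint is treated in the same way. So, on bounded time intervals,
\begin{equation}\label{e:holder}
\E|Y^N(s,t)-Y^N(s',t')|\le C(|s-s'|+|t-t'|)^c+o(1).
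\end{equation}
In particular $Y^N$ is tight in $L^1_{\rm loc}$.

\begin{definition}
A \emph{marked Brownian motion} is a subsequential limit $(W,Y,Z)$ of these triples. For $I=[s,t]$ we put $Z(I)=Z(s,t)$. We define $Y(I)$ as the lower limit, as $j\to\infty$, of the average of $Y$ over $[s,s+2^{-j}]\times[t-2^{-j},t]$, and as $0$ if $s=t$.
\end{definition}

Here $W$ is Brownian motion with variance $t/3$ per coordinate. We have $0\le Y(I)\le Z(I)$, and $Z$ is monotone and subadditive. By \eqref{e:holder}, $Y(I)$ is the limit of $Y^N(I)$ for each fixed $I$, and
\[
m(t):=\E\, Y([0,t])=\lim m_{tN}/M_N .
\]
The triple shifted by time $t$ has the original law and is independent of the restriction to $[0,t]$. Shifts are continuous in the topologies above, so the same holds at stopping times.

We shall use finitely many independent marked Brownian motions $W^1,\dots,W^q$ with distinct starting points. Each may be stopped at a deterministic time. Let $\cK$ be the union of their ranges. The starting and stopping points are called \emph{tips}, and each is a.s.\ visited only once. An \emph{interval} is a compact time interval of one of the paths, and $W(I)$ denotes its image. For an open set $U$ and $x,y\in\cK\cap U$, put
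\begin{equation}\label{e:D}
D_U(x,y)=\inf\sum_{j=1}^kY(I_j).
\end{equation}
The infimum is over all $x=x_0,x_1,\dots,x_k=y$ and intervals with $W(I_j)\subset U$ whose endpoints are mapped to $x_{j-1}$ and $x_j$, in either order. Continuity of $Z$ gives $D_U(x,y)\to0$ as $y\to x$ in $\cK$.

By Skorokhod's theorem we may assume that $q$ rescaled walks and their marks converge a.s., and that their last exit times from each ball stay bounded. Along a subsequence, $Y^N\to Y$ at almost every $(s,t)$. By Lemma~\ref{l:meet}, along a further subsequence the following holds too. Whenever the images of two rational intervals meet, the walks eventually meet during any fixed enlargements of these intervals. We call this the \emph{standard coupling}. In it, a \emph{lattice path} $\gamma$ is a path in the graph defined by the rescaled walks, and $|\gamma|$ is its number of edges divided by the normalizing constant.

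\subsection{Beads}

Fix $a\in(0,1/4)$. The \emph{ends} $I^-,I^+$ of an interval $I$ are its initial and final closed subintervals of length $a|I|$. Its \emph{core} $I^\circ$ is the closure of the remainder. We use the same words for their images. Put
\[
e(I)=Z(I^-)+Z(I^+),\qquad X(I)=Y(I)-e(I).
\]

\begin{definition}
An interval $I$ is a \emph{bead} if $W(I^-)\cap W(I^+)=\emptyset$ and the unstopped paths visit $W(I^\circ)$ only at times in the interior of $I$. A continuous path \emph{crosses} the bead if it has a subpath in $W(I^\circ)$ with one endpoint in each end.
\end{definition}

\begin{lem}\label{l:transfer}
In the standard coupling the following hold a.s.
\begin{enumerate}
\item[(a)] If visited lattice points converge to $x,y\in\cK\cap U$, they are joined by lattice paths in $U$ with $|\gamma_N|\le D_U(x,y)+o(1)$.
\item[(b)] Let $\gamma_N$ stay within $o(1)$ of the core of a bead $I$, with one endpoint within $o(1)$ of each end. Then $\liminf|\gamma_N|\ge X(I)$.
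\item[(c)] Every lattice path in a given bounded set is, as a parametrized curve, within $o(1)$ of a path in $\cK$. The error is uniform over the lattice paths.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose two sequences of lattice times converge to times at which the Brownian positions agree. By the last property of the coupling and the continuity of $Z$, the two lattice points are joined at cost $o(1)$, using only times close to the two limits.

For (a), shrink each $I_j$ slightly, to an interval at which $Y^N$ converges to a value less than $Y(I_j)+\varepsilon$. Join consecutive intervals by the preceding observation.

For (b), write $I=[s,t]$. For small $b>0$, the core is at positive distance from all points visited outside $[s+2b,t-2b]$. So $\gamma_N$ eventually uses only the walk during that interval. Connect its endpoints at cost $o(1)$ to points visited during $I^-$ and $I^+$. For $s'\in[s,s+b]$ and $t'\in[t-b,t]$ this gives $Y^N(s',t')\le|\gamma_N|+e(I)+o(1)$. Now average over $(s',t')$.

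For (c), divide the relevant bounded range of times into finitely many intervals with small images. If two of the images are disjoint, the corresponding lattice pieces are eventually disjoint and non-adjacent. Thus each change of piece made by a lattice path can also be made in $\cK$.
\end{proof}

We shall twice create beads by the following device, which we call \emph{steering}. Reserve finitely many deterministic time slots, and condition on the increments in them. Suppose that each slot has disjoint ends. Almost surely its first point lies neither on its core nor on its right end, and symmetrically for its last point. By the support theorem, the remaining pieces of path, the \emph{connectors}, follow any given polygonal arcs closely with positive probability. A Brownian range has zero two-dimensional Hausdorff measure \cite{MP}, and a closed set of this kind cannot disconnect a domain in $\R^3$. The arcs can therefore be drawn one after another, avoiding any given Brownian pieces and earlier arcs that do not contain their endpoints. In particular, a connector can be made to touch a slot only in the end to which it is attached.

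\begin{lem}\label{l:growth}
Every marked Brownian motion satisfies $\liminf_{t\to\infty}m(t)/\sqrt t>0$.
\end{lem}

\begin{proof}
The variable $\bar\ell(0,N)$ is at most the largest value of $\ell$ between two points of a time grid, plus twice the largest value of $\bar\ell$ on a grid interval. Since $\E Z([0,1])=1$, it follows that $m(\tau)>0$ for some $\tau\le1$. Choose $a$ and $c_1$ small and $L\ge10$ large. Then, with positive probability, an interval of length $\tau$ has $X\ge c_1$, disjoint ends, and diameter at most $L/4$. We show that many such intervals separate the past of $W$ from its future.

Let $\sigma_0=0$, let $x_i=W_{\sigma_i}$, and let $\sigma_{i+1}$ be the first exit time from $B(x_i,1)$ after $\sigma_i$. Put $\psi_i(y)=\min_{j\le i}|y-x_j|$. Let $f_i(y)$ be the probability that Brownian motion from $y$ avoids $\{\psi_i\le2L\}$, and set
\[
p_i=\max\{f_i(y):\ |y-x_i|=\psi_i(y)\in[3L,4L]\},\qquad\max\emptyset=0 .
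\]
The measure $\Delta f_K$ is a multiple of the equilibrium measure of $\{\psi_K\le2L\}$. Integrate against it a cutoff with bounded Laplacian which equals $1$ on $\{\psi_K\le3L\}$ and $0$ on $\{\psi_K\ge4L\}$. Since $f_K\le f_i$ for $i\le K$, the Newtonian capacity of $\{\psi_K\le2L\}$ is at most $C\sum_{i\le K}p_i$. This set contains $W[0,\sigma_K]$, so $\sum_{i\le K}\E p_i\ge c\sqrt K$.

Condition on the past at time $\sigma_i$, and take $y$ attaining $p_i$. Let $w$ be the point of the segment $[x_i,y]$ at distance $L$ from $x_i$. The ball $B'=B(y,|y-x_i|-1)$ is disjoint from the past and contains $B(w,L/2)$. We ask $W$ to do the following.
\begin{enumerate}
\item Go from $x_i$ to near $w$ in unit time, within $B(x_i,2L)$.
\item Perform a slot with the three properties above, inside $B(w,L/2)$.
\item Go to $B(y,1)$ in unit time, within $B'$.
\end{enumerate}
The two connectors are to be disjoint, and each is to touch the slot only in its own end, away from the core and the other end. By steering, and compactness in $y-x_i$, this has probability at least $c$. At the price of halving $c$, we may also require that $[\sigma_i,\sigma_i+3]$ contain at most $C$ of the times $\sigma_j$. By the Harnack inequality, $W$ afterwards avoids $\{\psi_i\le2L\}$ with probability at least $cp_i$. The slot is then a bead, and the range of $W$ before its core is disjoint from the range after its core.

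A fixed proportion of the slots so obtained are pairwise disjoint, and hence have disjoint cores. Also $\sigma_K\le2K$ outside an event of exponentially small probability. For $t\ge3K$, any lattice path from time $0$ to time $t$ must then pass through all these cores from one end to the other. Lemma~\ref{l:transfer}(b) gives $m(t)\ge c\sqrt K$ for large $K$.
\end{proof}

\begin{lem}\label{l:reg}
The bound \eqref{e:reg} holds for all $N$, with one constant $C$. Moreover $m_N\ge cM_N$.
\end{lem}

\begin{proof}
Call $N$ a record if $M_L/L^{1/4}\le M_N/N^{1/4}$ for all $L\le N$. There are infinitely many records, because $M_N\ge c\sqrt N$. Suppose that the ratios of consecutive records are unbounded. A limit along the records that precede the long gaps has $m(t)\le t^{1/4}$ for all $t\ge1$, contrary to Lemma~\ref{l:growth}. So the ratios are bounded, which gives \eqref{e:reg}. If $m_N/M_N\to0$ along a sequence, a limit would have $m(1)=0$. By subadditivity $m$ would vanish at all integers, which is again impossible.
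\end{proof}

From now on we normalize by $m_N$ instead of $M_N$, so that $m(1)=1$. Let $\cM$ be the set of all resulting limit laws, under either convention, together with their images under orthogonal maps of $\R^3$. It is closed under Brownian scaling followed by normalization. Uniformly over $\cM$ and $s\le t$,
\begin{equation}\label{e:M}
c\,\frac st\le\frac{m(s)}{m(t)}\le C\Big(\frac st\Big)^{1/4},\qquad \pr[Z([0,t])>v\,m(t)]\le Ce^{-cv}.
\end{equation}

\section{Unavoidable beads}\label{s:beads}

\subsection{Thinning}

We first show that the removal of a few small cubes at random shatters the whole trace.

\begin{prop}\label{p:thin}
Let $\cK$ be the trace of $q$ independent Brownian motions, each started uniformly on $\partial B(1)$ or on $\partial B(4)$. Let $\varepsilon=2^{-j}$. Independently for each $z\in\varepsilon\Z^3$, remove the cube $z+(-2\varepsilon,2\varepsilon)^3$ with probability $\varepsilon^{1/4}$. The probability that the remainder of $\cK\cap B(4)$ contains a compact connected set of diameter at least $1/2$ tends to $0$ as $j\to\infty$.
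\end{prop}

Let $\varphi$ be the Gaussian free field on the metric graph of $\Z^3$, with covariance $g$ at the vertices. We use the following results.
\begin{enumerate}
\item[(F1)] The sign clusters of $\varphi$ are bounded, and are the clusters of a Poisson loop soup \cite{Lu}.
\item[(F2)] The field $\frac12(\varphi-\sqrt{2u})^2$ has the law of $\frac12\varphi^2$ plus the occupation field of an independent metric graph interlacement at level $u$. The latter field is positive on all traversed edges, and its positivity set has only unbounded components \cite[Section 6]{Lu}.
\item[(F3)] The probability that $\{\varphi\ge0\}$ connects $B(r)$ to $B(R)^c$ is at most $C(r/R)^{1/2}$, for $1\le r<R$ \cite[Theorem 1.2]{CD}.
\end{enumerate}
As in \cite{Lu}, (F1) and (F2) have two consequences. The traversed edges of $\cI^u$ can be coupled to lie in $\{\varphi>-\sqrt{2u}\}$. For $h>0$, the components of $\{\varphi>h\}$ can be coupled to be among those sign clusters of a free field which avoid an independent copy of $\cI^{h^2/2}$.

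\begin{proof}[Proof of Proposition~\ref{p:thin}]
Let $n$ be a large power of $2$. Put $s=\varepsilon n$ and $\Lambda=[-5n,5n]^3$. Independently for each $z\in s\Z^3\cap\Lambda$, delete $Q_z=z+[-s,s]^3$ with probability $p$. Let $F$ indicate that the undeleted part of $\{\varphi>h\}\cap\Lambda$ contains a connected set of diameter at least $n/4$ whose vertex set has capacity at least $\varepsilon^{1/5}n$. Write $P(h,p)=\E F$.

\emph{Step 1: trading deletions for a change of level.} Let $\chi_z$ be the product of three tent functions, equal to $1$ at $z$ and vanishing outside $Q_z$. These functions are linear on edges and sum to $1$ on $\Lambda$. The Dirichlet inner product $\xi_z$ of $\varphi$ and $\chi_z$ is a centred Gaussian variable of variance at most $Cs$. The Cameron--Martin formula gives
\[
-\partial_hP=\sum_z\E[F\xi_z].
\]
Let $F^z\le F$ be the value of $F$ when $Q_z$ is deleted. It does not change when a multiple of $\chi_z$ is added to $\varphi$, so $\E[F^z\xi_z]=0$. Russo's formula gives $-\partial_pP\ge\sum_z\E[F-F^z]$. Truncating $\xi_z$ at $t\sqrt s$, where $t=\log(1/\varepsilon)$, we get
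\[
-\partial_hP=\sum_z\E[(F-F^z)\xi_z]\le-t\sqrt s\,\partial_pP+C\varepsilon^{-3}\sqrt s\,e^{-ct^2}.
\]
Put $h_0=-\sqrt{2/n}$ and $h_1=h_0+\varepsilon^{1/4}/(t\sqrt s)$. Integration along the segment from $(h_0,\varepsilon^{1/4})$ to $(h_1,0)$ yields
\begin{equation}\label{e:AG}
P(h_0,\varepsilon^{1/4})\le P(h_1,0)+C\varepsilon^{-3}e^{-ct^2}.
\end{equation}

\emph{Step 2: the positive level.} Let $J$ be the number of sign clusters of diameter at least $n/4$ that meet $\Lambda$. Cover $\Lambda$ by boundedly many balls of radius $cn$. By (F3), if $c$ is small, each ball meets such a cluster with probability at most $1/2$. After some clusters have been explored, the loops avoiding them form a restriction of the original soup. So the number of such clusters meeting one ball has a geometric tail, and $\E J\le C$. For small $\varepsilon$ we have $h_1\ge c\varepsilon^{-1/4}/(t\sqrt n)$. A set $A$ avoids $\cI^{h^2/2}$ with probability $e^{-h^2\capa(A)/2}$, and therefore
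\begin{equation}\label{e:pos}
P(h_1,0)\le C\exp\big(-c\,\varepsilon^{-3/10}/t^2\big).
\end{equation}

\emph{Step 3: return to Brownian motion.} With probability bounded below, $\cI^{1/n}$ has at least $q$ trajectories meeting $B(4n)$. Their forward parts, rescaled by $n$, converge to Brownian motions started uniformly on $\partial B(4)$. A start on $\partial B(1)$ is obtained by conditioning a path to hit that sphere, at a further bounded cost. By \eqref{e:AG} and \eqref{e:pos}, the probability that these $q$ walks contain an undeleted connected set as in the definition of $F$ tends to $0$ with $\varepsilon$, uniformly in large $n$.

Fix $T$ so large that the Brownian motions are unlikely to visit $B(4)$ after time $T$. Divide $[0,T]$ into cells of length $\varepsilon^{2.1}$. Let $n\to\infty$ and then $\varepsilon\to0$. With probability tending to $1$, each cell together with its two neighbours has image of diameter less than $\varepsilon/2$. By \eqref{e:cap}, the walk also has capacity at least $\varepsilon^{1.1}n$ on each cell.

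Suppose a set $\Gamma$ as in the proposition exists. The cells that meet $\Gamma$ have a connected intersection graph. By Lemma~\ref{l:meet}, the walks on these cells and their neighbours form a connected set, with probability tending to $1$. This set avoids the deleted cubes $Q_z$. It includes $c/\varepsilon$ cells at distances approximately $4\varepsilon n,8\varepsilon n,\dots$ from one point. The average of their normalized equilibrium measures has energy at most $C(\varepsilon^{-0.1}+t)/n$. So the capacity of the set is at least $c\varepsilon^{0.1}n\ge\varepsilon^{1/5}n$. We have just seen that such a set is unlikely to exist.
\end{proof}

\subsection{From thinning to beads}

From here on the paths may carry two sets of marks, provided the Markov property holds jointly. Radii denoted by $r$ are powers of $2$.

A \emph{passage} at radius $r$ about $z$ begins when a path hits $\{r\le|x-z|\le4r\}$ and ends when it next leaves $\{r/2<|x-z|<8r\}$. We list the successive passages path by path, with their marks. A \emph{reference sequence} consists of independent passages, each started uniformly on a prescribed one of $\partial B(z,r)$ and $\partial B(z,4r)$. A property of finite sequences of passages is \emph{$(k,\delta)$-likely} if it has probability at least $1-\delta$ for every reference sequence of length at most $k$. The next lemma is proved in the Appendix.

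\begin{lem}\label{l:scales}
For every $A$ there are $k$ and $\delta>0$ with the following property. Let $r_1>\dots>r_h$ have consecutive ratios $32$, and let $q$ independent marked Brownian motions start outside $B(z,16r_1)$. For each $i$ let $E_i$ be a $(k,\delta)$-likely property at radius $r_i$. Then, outside an event of probability $C(q,A)e^{-Ah}$, there is an $i$ such that:
\begin{enumerate}
\item[(i)] the passages at radius $r_i$ satisfy $E_i$;
\item[(ii)] $\cK\cap B(z,4r_i)$ is covered by finitely many intervals with images in $B(z,9r_i)$, whose $Z$-marks sum to at most $k\,m(r_i^2)$.
\end{enumerate}
\end{lem}

Call $\cT\subset\{4^{-j}:j\ge0\}$ \emph{syndetic} if its set of exponents $j$ is infinite and has bounded gaps. Fix such a set. For each $\tau\in\cT$, let $G_\tau$ be an event for the marked increments on $[0,\tau]$. Assume that $\pr[G_\tau]\ge c_0>0$ and that the two ends are disjoint on $G_\tau$. A bead is \emph{good} if its duration $\tau$ is in $\cT$ and its marked increments satisfy $G_\tau$.

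\begin{prop}\label{p:beads}
For all $k$ and $\delta>0$ there is $c>0$ such that the following property is $(k,\delta)$-likely at every radius $r\le1$. The passages contain a finite family of good beads, lying in $\{r<|x-z|<4r\}$ and of duration at least $cr^2$, such that every path in the passages from $\partial B(z,2r)$ to $\partial B(z,3r)$ crosses one of them.
\end{prop}

Here beads are understood relative to the passages. They are then beads for the whole configuration, since nothing else enters the shell.

Proposition~\ref{p:thin} does not imply this directly, because the location of beads depends on the trace. The remedy is a local configuration that connects as much as possible when its beads may be crossed, and as little as possible when they may not.

When a passage ends on $\partial B(z,r/2)$ and the next begins on $\partial B(z,r)$, they are joined by an \emph{inner excursion}. Given everything else, the inner excursions are independent marked Brownian motions in $B(z,r)$, conditioned on their exit points. We attach inner excursions to reference sequences by the same rule. Let $\Pi$ be the event that:
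\begin{enumerate}
\item[($\Pi1$)] the inner excursions and the passages meeting $\overline{B(z,r)}$ have connected union;
\item[($\Pi2$)] the inner excursions contain a finite family of good beads in $B(z,r)$, of duration at least $c_2r^2$, with the following property. Any path in the passages and inner excursions that joins two different components of the union of the passages crosses one of these beads.
\end{enumerate}
If there is no inner excursion, let $\Pi$ be the sure event. Call the passages \emph{flexible} if $\Pi$ has conditional probability at least $c_2$ given them.

\begin{lem}\label{l:flex}
For all $k$ and $\delta>0$, flexibility is $(k,\delta)$-likely at every radius $r\le1$, provided $c_2$ is small enough.
\end{lem}

\begin{proof}
Rescale to $r=1$ and fix a typical reference sequence with at least one inner excursion. Each endpoint of an inner excursion lies on exactly one passage. On each passage that meets the closed unit ball, choose a point of the open ball lying on no other passage. Call these points, and the endpoints of the inner excursions, stations.

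We ask the first inner excursion to visit all the chosen points, and the others to go straight from their first station to their last. Between any two consecutive stations we reserve a slot of duration $\tau$. Assign to the slots disjoint balls inside the unit ball that avoid the passages. If $\tau$ is small, the increments on a slot satisfy the rescaled event $G$ and fit well inside the assigned ball with probability at least $c_0/2$.

Condition on such increments and steer. With positive probability the connectors are pairwise disjoint, each touches the slots only in the ends attached to it, and each meets exactly one passage, namely that of its station. To make a connector meet its passage, bring it near the station and use that a Brownian range is not polar. Conditioning on the exit points only introduces a positive density up to the last slot.

On this event the slots are beads, and ($\Pi1$) holds. Enlarge each component of the union of the passages by its connectors and their attached ends. The enlarged sets are compact and disjoint. All that remains is the cores, which are disjoint and meet the enlarged sets only in their own two ends. This proves ($\Pi2$).

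The conditional probability of $\Pi$ is thus at least $\E[f\prod_j\mathbf 1_{G_j}]$. Here the $G_j$ are independent events, one for each slot, of probability at least $c_0/2$. The function $f$ of the increments is positive for a.e.\ admissible choice, and depends only on the passages and $\tau$. So the expectation has a positive lower bound that does not depend on the events $G_j$.

Finally, choose $\tau_1$ so that all $\tau\le\tau_1$ are small enough, outside probability $\delta/2$. As $\cT$ is syndetic, for each $r$ there is $\tau\in[c\tau_1,\tau_1]$ with $\tau r^2\in\cT$. Only finitely many values of $\tau$ occur, so $c_2$ can be chosen uniformly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:beads}]
Rescale to $z=0$, $r=1$. All the estimates below are uniform under this rescaling. Extend the passages of a reference sequence to infinite Brownian motions, with trace $\cK$. Declare each point of $\varepsilon\Z^3\cap\{3/2\le|x|\le7/2\}$ a \emph{seed}, independently with probability $\varepsilon^{1/5}$. Outside probability $C\varepsilon$, every ball of radius $\varepsilon^{29/30}$ about a grid point contains fewer than $40$ seeds.

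\emph{Grouping.} Put $L=\varepsilon^{-1/4000}$, and give each seed a ball of radius $4\varepsilon L$. As long as two balls meet, discard the smaller, multiply the radius of the larger by $3L$, and merge their groups of seeds. A group of $j$ seeds has radius at most $4\varepsilon L(3L)^{j-1}$, which is less than $\varepsilon^{29/30}$ for $j\le80$. By induction all groups have fewer than $40$ seeds. We end with disjoint balls $B(z_\alpha,R_\alpha)$. For each seed in group $\alpha$, the cube of side $4\varepsilon$ about it lies in $B(z_\alpha,R_\alpha/L)$.

There are at least $c\log(1/\varepsilon)$ radii with consecutive ratios $32$ in $[2R_\alpha/L,R_\alpha/16]$. Apply Lemma~\ref{l:scales} with a large absolute constant $A$, and then choose $c_2$ by Lemma~\ref{l:flex}. Outside probability $C\varepsilon$, every group has one of these radii at which its passages are flexible. Let $r_\alpha$ be the largest.

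\emph{Coupling.} The event that the radii $r_\alpha$ take given values does not depend on the inner excursions at those radii. So, given the seeds, the radii and everything outside the inner excursions, the families $\omega_\alpha$ of inner excursions are independent, with their usual conditional laws $\mu_\alpha$. Using extra randomness, choose a subevent $\Pi_\alpha$ of $\Pi$ of conditional probability exactly $c_2$. Let $\beta_\alpha$ be its indicator. Define $\omega'_\alpha$ independently for each $\alpha$ as follows.
\begin{itemize}
\item If $\beta_\alpha=1$, sample $\omega'_\alpha$ afresh from $\mu_\alpha$.
\item If $\beta_\alpha=0$, put $\omega_\alpha'=\omega_\alpha$ with probability $1-c_2$. Otherwise sample it from $\mu_\alpha(\cdot\mid\Pi_\alpha)$.
\end{itemize}
Given either value of $\beta_\alpha$, the law of $\omega'_\alpha$ is $\mu_\alpha$. For a group with no flexible radius, change nothing and let $\beta_\alpha$ be an independent coin of mean $c_2$. The new trace $\cK'$ has the law of $\cK$, and is independent of the seeds and of the $\beta_\alpha$.

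Retain each seed independently with probability $c_2/40$. This can be coupled with the $\beta_\alpha$ so that retained seeds occur only in groups with $\beta_\alpha=1$. For small $\varepsilon$ their density exceeds $\varepsilon^{1/4}$. By Proposition~\ref{p:thin}, with probability tending to $1$, the set
\begin{equation}\label{e:aux}
\big(\cK'\cap\{7/4\le|x|\le13/4\}\big)\setminus\bigcup_{\beta_\alpha=1}B(z_\alpha,r_\alpha/2)
\end{equation}
contains no compact connected set of diameter at least $1/2$.

\emph{Conclusion.} Take the beads given by ($\Pi2$) in all groups with $\beta_\alpha=1$. Suppose a path $\gamma$ in $\cK\cap\{2\le|x|\le3\}$ joins the two boundary spheres and crosses none of them. Trim it so that its endpoints lie outside the balls $B(z_\alpha,r_\alpha)$. Each excursion of $\gamma$ into one of these balls begins and ends on passages about $z_\alpha$.

If $\beta_\alpha=1$, then by ($\Pi2$) both endpoints lie in one component of the union of those passages, and we replace the excursion by that component. If $\beta_\alpha=0$ and $\omega_\alpha$ was resampled, we replace it by the connected set that ($\Pi1$) provides in $\cK'$. Otherwise we keep it. Passages avoid $B(z_\alpha,r_\alpha/2)$, so the result is a compact connected subset of \eqref{e:aux} of diameter at least $1/2$.

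Hence, for a fixed small $\varepsilon$, no such $\gamma$ exists outside probability $\delta$. A bead crossed by a path in the original passages belongs to one of those passages, so we may discard the other beads.
\end{proof}

\section{Comparison of marks}\label{s:comp}

Consider two elements of $\cM$, realized as marks $(Y,Z)$ and $(Y',Z')$ over the same Brownian motions. We assume that they are either identical or conditionally independent given the paths. The joint Markov property holds in both cases. Indeed, given a path, the marks before and after a fixed time are independent, and each part depends only on its own increments. Primes will indicate quantities defined from the second marks.

\begin{prop}\label{p:comp}
Suppose that $m'(\tau)\le\lambda m(\tau)$ for all $\tau$ in a syndetic set $\cT$. Put the first marks in the standard coupling. Almost surely, for all lattice paths $\gamma_N$ that stay in a compact subset of an open set $U$ and whose endpoints converge to $x$ and $y$,
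\[
D'_U(x,y)\le\lambda\liminf|\gamma_N|.
\]
If $x\ne y$, then $\liminf|\gamma_N|>0$.
\end{prop}

\begin{proof}
Dividing the second marks by $\lambda$, we may take $\lambda=1$. By \eqref{e:M}, $m'(t)\le Cm(t)$ for all $t\le1$. Fix $\eta\in(0,1)$. For $I=[0,\tau]$ with $\tau\in\cT$, put
\[
V=(1+\eta)X(I)-Y'(I)-e'(I).
\]
If the parameter $a$ defining the ends is small, then \eqref{e:M} gives $\E V\ge\eta m(\tau)/2$ and $\E V^2\le Cm(\tau)^2$. Thus $\pr[V\ge\eta m(\tau)/4]\ge c\eta^2$. The probability that the ends meet tends to $0$ with $a$. We may therefore take for $G_\tau$ the event that $V\ge\eta m(\tau)/4$ and the ends are disjoint. Good beads satisfy
\begin{equation}\label{e:good}
X(I)\ge\eta\, m(|I|)/8,\qquad Y'(I)+e'(I)\le(1+\eta)X(I).
\end{equation}

Fix a compact set containing no tip, and let $\varepsilon=2^{-j}$. At each nearby $z\in\varepsilon\Z^3$, apply Lemma~\ref{l:scales} to radii in $[\varepsilon,\sqrt\varepsilon\,]$. Use the property from Proposition~\ref{p:beads} in (i), and the second marks in (ii). For large $A$, the failure probability is at most $C\varepsilon^4$. By the Borel--Cantelli lemma, for all small $\varepsilon$ each such $z$ has a radius $r=r(z)\in[\varepsilon,\sqrt\varepsilon\,]$ with the following properties.
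\begin{enumerate}
\item[(A)] Every path in $\cK$ from $B(z,2r)$ to $\partial B(z,3r)$ crosses one of finitely many good beads in $B(z,4r)$, each with $X\ge c_3m(r^2)$.
\item[(B)] Every path in $\cK\cap B(z,4r)$ has $D'_U$-diameter at most $C_3m(r^2)$, provided $B(z,9r)\subset U$.
\end{enumerate}
For (B), join two points of the path through a chain of distinct intersecting intervals from the cover in (ii). Stopping the Brownian motions does no harm: the covering intervals can be truncated, and a bead whose image contains no tip lies wholly before or wholly after the stopping time.

By (A) and Lemma~\ref{l:transfer}(b,c), lattice paths in a bounded set whose diameters are bounded below have lengths bounded below. Here we pass to a subpath that stays away from the tips. This proves the last assertion of the proposition. It also shows that lattice paths parametrized by length are asymptotically equicontinuous.

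We may thus assume that $\gamma_N$ converges uniformly to $\gamma:[0,T]\to\cK$, where $T=\liminf|\gamma_N|<\infty$. For $J\subset[0,T]$ let $D'(J)$ be the $D'_U$-distance between the endpoints of $\gamma|_J$. Suppose $\gamma|_J$ lies in the core of a good bead $I$, with $W(I)\subset U$, and joins its ends. Then Lemma~\ref{l:transfer}(b) and \eqref{e:good} give
\begin{equation}\label{e:cross}
|J|\ge X(I),\qquad D'(J)\le Y'(I)+e'(I)\le(1+\eta)|J|.
\end{equation}
Erase the portion between the first and last visit to each tip. By continuity of $D'_U$, it is then enough to treat the case where $\gamma$ avoids the tips.

Let $H=\sup_JD'(J)/|J|$. Given $J$, cut it into consecutive intervals $J_i$ as follows. At the start of $J_i$, choose a grid point $z$ within $\varepsilon$ of the current position, and continue until $\gamma$ reaches $\partial B(z,3r)$, where $r=r(z)$. The last, incomplete, interval has $D'=o(1)$ as $\varepsilon\to0$, by (B). Every other $J_i$ contains an interval $J_i^*$ which satisfies \eqref{e:cross} and has $|J^*_i|\ge c_3m(r^2)$. With (B), this shows that $H\le C_3/c_3$.

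Suppose $H>1+\eta$, and put $b=\min(c_3/C_3,1)$. If $|J_i|\ge C_3m(r^2)$, then $D'(J_i)\le|J_i|$. Otherwise $|J_i^*|\ge b|J_i|$, and
\[
D'(J_i)\le H(|J_i|-|J_i^*|)+(1+\eta)|J_i^*|.
\]
In both cases $D'(J_i)\le(H-b(H-1-\eta))|J_i|$. Summing over $i$ and letting $\varepsilon\to0$ contradicts the definition of $H$. Hence $H\le1+\eta$, and $\eta$ was arbitrary.
\end{proof}

\begin{thm}\label{thm:unique}
There is $\theta\in[1/2,1]$ such that $m(t)=t^\theta$ for every element of $\cM$. The mark $Y$ is a measurable function of $W$. This function is the same for all elements of $\cM$, and in particular is invariant under isometries of $\R^3$.
\end{thm}

\begin{proof}
Take identical marks and $\lambda=1$ in Proposition~\ref{p:comp}, and use Lemma~\ref{l:transfer}(a). For one path stopped at time $t$, we find that $Y([0,t])=D_{\R^3}(W_0,W_t)$ a.s. The proposition therefore says that, for any two elements of $\cM$,
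\begin{equation}\label{e:order}
m'\le\lambda m\text{ on a syndetic set}\quad\Longrightarrow\quad Y'([0,t])\le\lambda Y([0,t])\text{ a.s., for every }t.
\end{equation}

Let $\lambda_+$ and $\lambda_-$ be the supremum and infimum of $m(4)$ over $\cM$. By a diagonal argument both are attained. Take an element with $m(4)=\lambda_+$, and compare it with its rescaling, whose mean function is $m(4t)/m(4)$. By \eqref{e:order}, for every $\eta>0$ the set of $\tau=4^{-j}$ with $m(4\tau)\le(\lambda_+-\eta)m(\tau)$ is not syndetic. Rescale to the start of longer and longer gaps, with $\eta\to0$. A diagonal limit is an element with $m_+(4^{-j})=\lambda_+^{-j}$ for all $j\ge0$. In the same way we get an element with $m_-(4^{-j})=\lambda_-^{-j}$.

If $\lambda_+>\lambda_-$, then $m_+/m_-\to0$ along the powers $4^{-j}$, and \eqref{e:order} gives $m_+(1)=0$. This is false, so $m(4)$ is constant on $\cM$. By scaling, so is each $m(4^{-j})$.

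Now \eqref{e:order} applies with $\lambda=1$, in both directions, to any two elements. Hence $Y=Y'$ a.s.\ on each fixed interval, and so as elements of $L^1_{\rm loc}$. Conditionally independent variables that are equal are functions of the conditioning variable. Finally, $m$ is the same for all elements, so scaling gives $m(st)=m(s)m(t)$. Thus $m(t)=t^\theta$, and the range of $\theta$ follows from \eqref{e:M} and Lemma~\ref{l:growth}.
\end{proof}

Every subsequence has a further subsequence converging to an element of $\cM$. So $m_{tN}/m_N\to t^\theta$, as claimed in Theorem~\ref{thm:main}.

\section{Upper bound}\label{s:upper}

Write $n=1/u$ and $a_n=m_{\lfloor n^2\rfloor}$. We begin with a quantitative form of the connectivity theorem of \cite{PT,RS}, in which a third trajectory is allowed.

\begin{lem}\label{l:moments}
For every $p$, all large $R$ and all $n\ge1$, the following holds outside probability $C(p)R^{-p}$. The set $\cI^{1/n}\cap B(Rn)$ is nonempty, and any two of its points are joined inside $B(R^2n)$ by a path of length at most $3R^3a_n$.
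\end{lem}

\begin{proof}
The number of trajectories meeting $B(Rn)$ is Poisson, with mean of order $R$. Cover the visits of each by stretches of $R^2n^2$ steps, starting each stretch at the first visit not yet covered. The number of stretches has a geometric tail. By \eqref{e:cap} and \eqref{e:tail}, outside probability $C(p)R^{-p}$, each trajectory has at most $R$ stretches and all of them are regular. By this we mean that they stay in $B(R^{1.1}n)$, have capacity at least $R^{0.9}n$, and have $\bar\ell\le R^3a_n$.

Fix two regular stretches. Consider the trajectories that hit the first, and then hit the second within $R^{2.2}n^2$ steps. By \eqref{e:hit} their intensity is at least
\[
c\,n^{-1}(R^{0.9}n)^2/(R^{1.1}n)=cR^{0.7}.
\]
Those that leave $B(R^2n)$, or have $\bar\ell>R^3a_n$, during these steps have intensity $o(1)$. By the Mecke formula, the expected number of pairs of regular stretches with no suitable link is at most $CR^4e^{-cR^{0.7}}$.
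\end{proof}

After rescaling by $n$, the trajectories meeting $B(Rn)$ converge to a Poisson number of Brownian motions started uniformly on $\partial B(R)$. This is the local description of a Brownian interlacement \cite{Sz3} of a fixed intensity. Its law is invariant under isometries. It is mixing under translations, because the intensity of trajectories meeting two distant compact sets tends to zero.

By Theorem~\ref{thm:unique}, $Y$ is a function of the trajectories. So \eqref{e:D} defines a distance $D=\lim_{R\to\infty}D_{B(R)}$ on the Brownian interlacement, and this construction commutes with isometries. We again write $[x]$ for the a.s.\ unique point of the trace nearest to $x$.

By Lemma~\ref{l:moments} and Proposition~\ref{p:comp}, the $D$-diameter of the trace in any fixed ball has finite moments of all orders, and so has $D([0],[x])$. The shape theorem of \cite{Bj} says that a stationary ergodic pseudometric on $\Z^3$ with a finite moment of order greater than $3$ satisfies $D(0,x)=\mu(x)+o(|x|)$ a.s., for a deterministic seminorm $\mu$. In our case $\mu$ is rotation invariant, so $\mu(x)=\kappa|x|$ for some $\kappa\in[0,\infty)$. The moment bounds let us pass from $\Z^3$ to all points $y$ of the trace:
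\begin{equation}\label{e:shape}
D([0],y)=\kappa|y|+o(|y|)\quad\text{a.s.},\qquad \E D([0],[x])=\kappa|x|+o(|x|).
\end{equation}

Lemma~\ref{l:moments} also shows that $d_{1/n}([0],[\lfloor nx\rfloor])/a_n$ is uniformly integrable for fixed $x$. Apply Lemma~\ref{l:transfer}(a) with $U=B(R)$, and let $R\to\infty$. With \eqref{e:rho} we obtain
\[
\limsup_{n\to\infty}\rho_{1/n}(\lfloor nx\rfloor)/a_n\le\E D([0],[x]).
\]
By cubic symmetry, the values of $\rho_u$ on unit vectors are comparable, uniformly in $u$. So the rounding is negligible. Replacing $x$ by $Ax$ and letting $A\to\infty$ gives
\begin{equation}\label{e:upper}
\limsup_{n\to\infty}\frac{n\rho_{1/n}(x)}{a_n}\le\kappa|x| .
\end{equation}

\section{Lower bound}\label{s:lower}

It remains to show that $\kappa>0$, and that nothing is gained on scales much larger than $n$. Fix a large number $b$, and put
\[
b_k=2^kb,\qquad L_0=b^2n,\qquad L_{k+1}=b_k^2L_k,\qquad u_0=1/n,\qquad u_{k+1}=\frac{u_k}{1+C_4/b_k},
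\]
with $C_4$ from Lemma~\ref{l:decouple}. Given $v_0>0$, let $v_{k+1}=(1-C_5/b_k)v_k$, where $C_5$ is a large absolute constant. Let $E_k(z)$ be the increasing event that some path in the interlacement from $B(z,L_k/b_k)$ to $B(z,L_k)^c$ has length less than $v_kL_k$. Let $p_k$ be its probability at level $u_k$.

\begin{lem}\label{l:renorm}
If $b$ is large and $p_0\le b^{-20}$, then $\rho_{(1-C/b)/n}(x)\ge(1-C/b)v_0|x|$ for all $x$.
\end{lem}

\begin{proof}
Take a grid of at most $Cb_k^9$ lattice points such that every point of $B(2L_{k+1})$ is at distance less than $L_k/b_k$ from one of them. Call a grid point $z$ bad if $E_k(z)$ occurs. We claim that $E_{k+1}(0)$ forces two bad points at distance at least $b_kL_k$.

Suppose there are no such points, and consider a crossing at scale $k+1$. Cut it into consecutive pieces, each starting in some $B(z,L_k/b_k)$ and ending on leaving $B(z,L_k)$. A piece changes the distance from the origin by at most $(1+2/b_k)L_k$. The pieces with bad $z$, together with the last incomplete piece, cover a set of such distances of measure at most $Cb_kL_k$. So there are at least $(1-C_5/b_k)L_{k+1}/L_k$ other pieces. Each has length at least $v_kL_k$, and the claim follows.

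Since $u_kL_k\ge b_k^2/2$, Lemma~\ref{l:decouple} gives
\[
p_{k+1}\le Cb_k^{18}\big(p_k^2+e^{-cb_k}\big).
\]
For large $b$, induction yields $p_k\le b_k^{-20}$ for all $k$. Also $u_k\ge(1-C/b)/n$ and $v_k\ge(1-C/b)v_0$. The lemma now follows from \eqref{e:rho} and monotonicity in the level.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $b$. By the last assertion of Proposition~\ref{p:comp}, the least length of a crossing from $B(bn)$ to $B(b^2n)^c$, divided by $a_n$, is bounded away from $0$ in probability. So $p_0\le b^{-20}$ for large $n$ if $v_0=c\,a_n/n$ with $c$ small enough. Lemma~\ref{l:renorm}, the regular variation of $a_n$, and \eqref{e:upper} show that $\kappa>0$.

Next let $v_0=(1-3/b)\kappa a_n/n$. We use the recursion with $L_0=An$, where $A\ge b^2$; increasing $L_0$ only improves the estimates in Lemma~\ref{l:renorm}. By Proposition~\ref{p:comp} with identical marks,
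\[
\limsup_{n\to\infty}p_0\le\pr\Big[D\big(\overline{B(A/b)},\,\partial B(A)\big)\le(1-3/b)\kappa A\Big].
\]
By \eqref{e:shape} and the triangle inequality, the right side tends to $0$ as $A\to\infty$. Fix $A$ for which it is less than $b^{-20}$. Given a small $u$, apply Lemma~\ref{l:renorm} with $n=(1-C/b)/u$. Regular variation gives
\[
\liminf_{u\to0}\frac{\rho_u(x)}{u\,m_{\lfloor u^{-2}\rfloor}}\ge(1-C/b)\,\kappa|x| .
\]
Let $b\to\infty$ and combine with \eqref{e:upper}. Pointwise convergence of norms is uniform on the unit sphere. The distance $D$, and with it $\kappa$, does not depend on the convention.
\end{proof}

\section{Open questions}

The proof does not give the value of $\theta$. The expectation in \cite{HPR} that $\rho_u$ grows more slowly in dimension three than the power $u^{-1/2}$ amounts, by Theorem~\ref{thm:main}, to the inequality $\theta<3/4$. Is it true?

Does $m_N/N^\theta$ converge to a positive limit? If so, $\rho_u(x)$ would be asymptotic to a constant times $u^{1-2\theta}|x|$. A polynomial rate in Proposition~\ref{p:comp} should settle this, and should also give a rate for the convergence of the shape, as in \cite{HLPS}.

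\section{Appendix}

The first lemma is proved by a well-known hitting argument of Lawler \cite{La}.

\begin{lem}\label{l:meet}
Let independent rescaled walks converge a.s.\ to Brownian motions. Let $I,J$ be fixed intervals, and let $\hat I,\hat J$ be fixed neighbourhoods of them, disjoint if they belong to the same path. The probability that $W(I)$ meets $W(J)$, while the walks on $\hat I$ and $\hat J$ do not meet, tends to $0$.
\end{lem}

\begin{proof}
If the intervals belong to one path, let $I$ be the earlier. Fix a small $\varepsilon$. Consider the times $t\in\varepsilon^2\Z$ within $\varepsilon^2$ of $I$, the rescaled positions $x_t$ of the walk at these times, and the radii $r=8^j\in[\varepsilon^{1/2},\varepsilon^{1/4}]$. Call $(t,r)$ thick if the piece of walk between the first exits after $t$ from $B(x_t,r)$ and $B(x_t,2r)$ has lattice capacity at least $r\sqrt N/L$. By \eqref{e:cap}, the conditional probability of this, given the past, is close to $1$ when $L$ is large. For a suitable fixed $L$, outside probability $C\varepsilon$, at least half of the radii are thick for every $t$.

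If $W(I)$ meets $W(J)$, then with high probability the second walk comes within $\varepsilon^{1/2}$ of some $x_t$ during $J$. Stop it there. By \eqref{e:hit}, at each thick radius it has conditional probability at least $c/L$ of hitting the corresponding piece between its exits from $B(x_t,r)$ and $B(x_t,8r)$. It fails at all of them with probability at most $\varepsilon^c$. With probability tending to $1$ as $\varepsilon\to0$, all these exits take place during $\hat I$ and $\hat J$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:scales}]
Decompose each path at its successive visits to distinct spheres $\partial B(z,2^j)$. A step at radius $2^j$ runs until radius $2^{j-1}$ or $2^{j+1}$, and goes outward with probability $2/3$. Give it the weight $1+Z/m(4^j)$, where $Z$ is its mark. By \eqref{e:M}, subadditivity and the exponential tail of exit times, the weights have uniformly bounded conditional exponential moments. The number of steps at radii at most $8r_1$ has an exponential tail. So their total weight $\Sigma$ satisfies $\pr[\Sigma>t]\le C(q)e^{-ct}$, with $c$ independent of $q$. Choose $C_1$ so that $\pr[\Sigma>C_1h]\le C(q)e^{-Ah}$.

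The steps at radii at most $4r_i$ give a cover as in (ii). Let $T_i$ be the sum of their marks. By \eqref{e:M}, $\sum_iT_i/m(r_i^2)\le C\Sigma$. The passages at all the radii $r_i$ are disjoint in time, and each contains a step, so there are at most $\Sigma$ of them. Hence, if $k$ is large and $\Sigma\le C_1h$, at least $h/2$ indices satisfy (ii) and have at most $k$ passages.

List all the passages path by path in time order, and label each by its index $i$ and its starting sphere. There are at most $C(q)C^{C_1h}$ possible label sequences of length at most $C_1h$. Given the past at the end of one passage, the starting point of the next has a bounded density with respect to the uniform law on its sphere. The same is true of the first passage of each path. So, on a given label sequence, the joint law of the passages is at most $C^{C_1h}$ times that of independent reference sequences. The probability that $h/2$ indices have at most $k$ passages and violate $E_i$, while $\Sigma\le C_1h$, is therefore at most $C(q)\,C^{C_1h}\,2^h\delta^{h/2}$. This is at most $C(q)e^{-Ah}$ for small $\delta$.
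\end{proof}

The last lemma is a version of Sznitman's sprinkling inequality \cite{Sz2}. We include the proof because we need it for edges, and with constants independent of $u$.

\begin{lem}\label{l:decouple}
There is $C_4$ such that the following holds for all large $b$ and $L$. Let $B_1,B_2$ be balls of radius $L+1$ whose centres are at distance at least $bL$. Let $E_i$ be an increasing event for the interlacement graph in $B_i$. Write $\pr^u$ for the law at level $u$, and put $u'=(1+C_4/b)u$. Then
\[
\pr^u[E_1\cap E_2]\le\pr^{u'}[E_1]\,\pr^{u'}[E_2]+Ce^{-cuL/b}.
\]
\end{lem}

\begin{proof}
Split each trajectory into legs. A leg begins on entering one ball and lasts until the trajectory enters the other. Since $e_{B_1\cup B_2}\le e_{B_i}$ on $B_i$, the first legs can be taken from two independent Poisson processes of walks, with intensities $u\sum_xe_{B_i}(x)P_x$. Each leg is followed by another with conditional probability at most $C/b$.

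Reveal a leg up to its last visit to its own ball, and reveal whether another leg follows. If one does, its starting point has conditional law at most $C$ times the normalized equilibrium measure of the other ball. This follows from the Harnack inequality at distance $4L$ from the centre of that ball; see \cite[Section 6.5]{LL}. The next leg can therefore be obtained by rejection sampling, with success probability at least $c$, from independent walks started from that equilibrium measure.

Provide for each ball an independent Poisson supply of such walks, with mean number $(u'-u)\capa(B_i)\ge cC_4uL/b$. The number of walks used is dominated by a compound Poisson variable with rate $CuL/b$ and summands with exponential tails. If $C_4$ is large, the supplies suffice outside probability $Ce^{-cuL/b}$. When they do, the graphs in $B_1$ and $B_2$ are contained in two independent interlacements at level $u'$.
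\end{proof}

\end{document}
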